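\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\n{\mathfrak{n}}
\newcommand\A{\mathfrak{a}}
\newcommand\eps{\varepsilon}
\newcommand\cP{\mathcal{P}}
\newcommand\cW{\mathcal{W}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cM{\mathcal{M}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\cD{\mathcal{D}}
\newcommand\cB{\mathcal{B}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title[Speed of convergence and volume of balls]{Speed of convergence to the limit shape and volume of large balls in nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

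\begin{abstract}
We show that a word metric on a co-compact subgroup of a simply connected nilpotent Lie group differs from its limit subFinsler metric by $O(n^{1-1/s})$ at distance $n$, where $s$ is the derived length. This exponent is optimal for every $s$. Earlier bounds had the nilpotency class in place of $s$. We then disprove the conjecture that balls in a finitely generated nilpotent group have cardinality $cn^Q+O(n^{Q-1})$: for every $\delta>0$ there is such a group in which the error term exceeds $n^{Q-\delta}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Asymptotic shapes}
Let $N$ be a simply connected nilpotent Lie group with Lie algebra $\n$, nilpotency class $r$ and derived length $s$. Let $H$ be a closed co-compact subgroup, and $\rho$ a left-invariant pseudodistance on $H$ which is periodic in the sense of \cite[Def.~4.1]{Br}. The basic example is the word metric of a compact symmetric generating set $\Omega\ni e$.

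Fix a complement $m_1$ of $[\n,\n]$, and let $\pi_1:N\to m_1$ be the projection. The \emph{limit norm} on $m_1$ is the stable norm of the quotient pseudodistance on $\pi_1(H)$. For a word metric, its unit ball is the convex hull of $\pi_1(\Omega)$. This norm defines a left-invariant subFinsler metric $d$ on $N$, and another one, $d_\infty$, on the graded group of $N$. If $N$ is stratified with first stratum $m_1$, then $d=d_\infty$.

Pansu \cite{Pa} for lattices, and Breuillard \cite[Thms.~1.4 and 6.2]{Br} in general, proved that $\rho(e,g)$, $d(e,g)$ and $d_\infty(e,g)$ are asymptotic as $g\to\infty$. It follows that
\begin{equation}\label{pansu}
\vol_H(\Omega^n)\sim c_\Omega n^{Q},
\end{equation}
where $Q$ is the homogeneous dimension of $N$. Breuillard's theorems cover all locally compact groups of polynomial growth. In that generality there is no rate of convergence \cite[Thm.~8.1]{Br}, and even on $\R$ there is none for arbitrary periodic metrics. We therefore consider nilpotent groups, and metrics which are \emph{coarsely geodesic}: any two points are joined by a map $\gamma$ from an interval with $\rho(\gamma(t),\gamma(t'))=|t-t'|+O(1)$.

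\subsection{Speed of convergence}
Burago \cite{Bu} showed that $\rho-d$ is bounded when $N$ is abelian. This fails for $\Z\times H_3(\Z)$, where the difference can be of order $\sqrt n$ at distance $n$ \cite[\S8.3]{Br}. For word metrics on lattices, Breuillard and Le Donne \cite{BL} bounded it by $O(n^{1-2/(3r)})$ when $r\ge3$. Gianella \cite{Gi} raised the exponent $2/(3r)$ to $1/r$ for the convergence to the asymptotic cone and for the volume (we quote his results from \cite{Ta,Bo}). Tashiro \cite{Ta} obtained bounded errors in non-singular $2$-step groups. Le Donne, Nicolussi Golo and Tettamanti \cite{LNT} refined the exponent $1/r$ for geodesic metrics on $N$, in terms of how far they are from Carnot metrics.

Our first result says that the relevant invariant is the derived length.

\begin{theorem}[Main theorem]\label{main}
If $\rho$ is a word metric on $H$, there is $C>0$ such that
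$$|\rho(e,g)-d(e,g)|\le C\big(1+d(e,g)\big)^{1-\frac1s}\qquad\text{for all } g\in H.$$
If $\rho$ is any coarsely geodesic periodic pseudodistance, the same holds with $\frac1{s+1}$ in place of $\frac1s$.
\end{theorem}

Since $s\le 1+\log_2r$, the exponent $1/s$ is larger than $1/r$ for every $r\ge3$. It equals $1/2$ for non-abelian metabelian groups of any class. It cannot be improved:

\begin{theorem}[Optimality]\label{sharp}
Let $s\ge2$ and $\kappa>0$. There are a lattice in a stratified group of derived length $s$, a word metric $\rho$ on it, and elements $g_n$ such that $\rho(e,g_n)=n$ and $d(e,g_n)\ge n+n^{1-\frac1s-\kappa}$ for all large $n$.
\end{theorem}

Breuillard and Le Donne \cite[\S4]{BL} expected two asymptotic left-invariant subFinsler metrics to differ by $O(\sqrt n)$ in every class. The examples with $s\ge3$ refute this, because the subFinsler metric defined by the convex hull of the generators is at most $\rho$ and is asymptotic to $d$.

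When $N$ is stratified, the balls of $d$ are dilates of one another. Theorem \ref{main} then gives:

\begin{corollary}[Stratified groups]\label{strat}
If $N$ is stratified, then $\vol_H(\Omega^n)=c_\Omega n^Q+O(n^{Q-1/s})$. Moreover $(\Omega^n,\frac1n\rho)$ is at Gromov--Hausdorff distance $O(n^{-1/s})$ from the unit ball of $d_\infty$.
\end{corollary}

For general $N$ it matters that we compare $\rho$ with $d$. For the comparison with $d_\infty$, no exponent larger than $1/r$ holds (Remark \ref{oneoverr}).

\subsection{A conjecture on the volume of balls}
Let $S$ be a finite symmetric generating set of a nilpotent group. Stoll \cite{St} proved that $|S^n|=c_Sn^Q+O(n^{Q-1})$ in class $2$. Whether this holds in every class is asked in \cite[\S8]{Br}, and it is stated as a folklore conjecture in \cite{BL}. Bodart \cite{Bo} disproved an auxiliary conjecture of \cite{BL} that was meant to lead to it, and extended the polynomial error terms to virtually nilpotent groups. The best general bound is Gianella's $O(n^{Q-1/r})$. We show that the conjecture is false, and that no positive exponent can replace $1$ in it.

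\begin{theorem}[No uniform error term]\label{volume}
For every $\delta\in(0,1)$ there are a finitely generated torsion-free nilpotent group $\Gamma$ and a finite symmetric generating set $S$ such that
$$|S^n|\ \ge\ c_Sn^Q+n^{Q-\delta}\qquad\text{for all large } n,$$
where $Q$ is the degree of growth and $c_S=\lim |S^n|/n^Q$. One can take $\Gamma$ of derived length at most $3$ and of class $O(\delta^{-15})$.
\end{theorem}

So the best exponent valid in class $r$ lies between $1/r$ and $O(r^{-1/15})$, and Corollary \ref{strat} fails without the stratification. The source of the large error term is a subFinsler sphere which is very rough from the Euclidean point of view.

\begin{corollary}[Rough spheres]\label{rough}
For every $\delta>0$ there is a Carnot group $G$ with a polyhedral norm whose unit sphere, in exponential coordinates, has lower box dimension at least $\dim G-\delta$ and infinite $(\dim G-1)$-dimensional Hausdorff measure.
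\end{corollary}

We do not decide whether the error term $O(n^{Q-1})$ holds for lattices in stratified groups, nor whether spheres always have $O(n^{Q-1})$ elements. Also, Theorem \ref{sharp} compares two metrics on the same group. It is not a lower bound for Gromov--Hausdorff distances.

\subsection{Organization of the paper}
Section 2 collects standard estimates. Theorems \ref{main} and \ref{sharp} are proved in Sections 3 and 4. Section 5 constructs the rough sphere and is independent of Sections 2--4. Section 6 combines it with Theorem \ref{main} to prove Theorem \ref{volume}.

Several ideas come from earlier work. Cutting a geodesic into pieces and correcting the accumulated error goes back to \cite{Pa}, and it is done inductively along the lower central series in \cite{Bo}. Section 4 starts from the generating set of \cite[\S8.3]{Br}. It iterates the positivity of the integral of a square, which is familiar from the Engel group (see \cite{Bo}). Central products of groups of different classes were used in \cite{LPT} to separate a group from its graded group by their Dehn functions. The second moment argument of \S\ref{count} is classical in metric Diophantine approximation.

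\section{Rescaled norms and co-compact subgroups}

We identify $N$ with $\n$ by the exponential map, and write $\rho(x)=\rho(e,x)$. Let $N^{(0)}=N\supset N^{(1)}\supset\dots\supset N^{(s)}=\{e\}$ be the derived series. A closed subgroup of a simply connected nilpotent group is co-compact if and only if it is Zariski dense \cite[Ch.~II]{Ra}. Hence $H\cap N^{(j)}$ is co-compact in $N^{(j)}$ for each $j$.

Complete $m_1$ to a decomposition $\n=\bigoplus m_p$ adapted to the lower central series, and let $\delta_t$ act on $m_p$ by $t^p$. Fix a Euclidean norm making the $m_p$ orthogonal, and put $|x|_\ell=|\delta_{1/\ell}x|$ for $\ell\ge1$. For $k\ge1$ we have
\begin{equation}\label{scale}
|x|_{k\ell}\le k^{-1}|x|_\ell,\qquad\text{and}\qquad |x|_{k\ell}\le k^{-2}|x|_\ell\ \text{ if } x\in N^{(1)}.
\end{equation}
The bracket is bounded for $|\cdot|_\ell$, uniformly in $\ell$. So by the Campbell--Hausdorff formula,
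\begin{equation}\label{bch}
|hxh^{-1}|_\ell=O(|x|_\ell),\qquad |x_1\cdots x_n|_\ell=O\Big(\sum|x_i|_\ell\Big),
\end{equation}
provided $|h|_\ell$ and $\sum|x_i|_\ell$ are $O(1)$. The constants do not depend on $\ell$ or $n$. Guivarc'h's theorem \cite[Prop.~4.5]{Br} says that, for every periodic $\rho$,
\begin{equation}\label{guiv}
\rho(x)=O(\ell)\iff |x|_\ell=O(1).
\end{equation}
Finally, if $h_i=y_1\cdots y_i$, then
\begin{equation}\label{collect}
y_1e_1\,y_2e_2\cdots y_ne_n=\Big(\prod_{i=1}^n h_ie_ih_i^{-1}\Big)h_n.
\end{equation}

\section{Induction on the derived series}

\subsection{Outline of the proof}
Let $\rho,\rho'$ be left-invariant coarsely geodesic periodic pseudodistances on $H$. For integers $1\le k\le\ell$, consider the following property, where the constants do not depend on $k$ and $\ell$.

\medskip
\noindent $P_j(k,\ell)$: \emph{for every $x\in H$ with $\rho(x)=O(\ell)$ there is $y\in H\cap xN^{(j)}$ with}
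$$\rho'(y)\le\rho(x)+O(\ell/k)\qquad\text{and}\qquad |y^{-1}x|_\ell=O(1/k).$$

We show that each step down the derived series multiplies $\ell$ by $k$. Modulo $N^{(j+1)}$, the errors made on $k$ consecutive pieces add up in a vector space, so boundedly many corrections cancel them all. We use Carath\'eodory's theorem in this form: a sum of $n$ vectors $v_i$ in a fixed vector space equals $\sum\lambda_iv_i$, where $0\le\lambda_i\le n$ and only $O(1)$ of the $\lambda_i$ are non-zero.

\subsection{Preliminary lemmas}
The corrections must lie in $H$, and the first lemma deals with the rounding errors. Fix $j\ge1$. Let $\A$ be the vector space $N^{(j)}/N^{(j+1)}$, with $H$ acting by conjugation, and let $\Lambda\subset\A$ be the image of $H\cap N^{(j)}$.

\begin{lemma}\label{round}
Let $g_0=e,g_1,\dots,g_n\in H$ have bounded increments $g_{t-1}^{-1}g_t$. Suppose that $v\in\Lambda$ is a sum of $O(1)$ terms $g_t\cdot\eps$ with $\eps\in\A$ bounded. Then $v$ is a sum of $O(1)$ terms $g_t\cdot f$ with $f\in\Lambda$ and $|f|=O(n+1)$.
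\end{lemma}

\begin{proof}
Let $\A_0=\A$, and let $\A_{p+1}$ be spanned by the $(h-1)\A_p$ with $h\in H$. These spaces decrease to $0$. Each $\A_p$ is spanned by $\Lambda\cap\A_p$, so its points are at bounded distance from $\Lambda\cap\A_p$. We prove the lemma when all the $\eps$ lie in $\A_p$, by descending induction on $p$.

Write $g_t\eps=\eps+\sum_{i\le t}g_{i-1}(g_{i-1}^{-1}g_i-1)\eps$. This gives $v=\eps_0+v'$, where $\eps_0$ is bounded and $v'$ is a sum of $O(n)$ terms $g_i\eps'$ with $\eps'\in\A_{p+1}$ bounded. Since $v\in\Lambda\cap(\eps_0+\A_{p+1})$, there is a bounded $f_0\in\Lambda\cap(\eps_0+\A_{p+1})$. Then $v-f_0$ is a sum of $O(n+1)$ terms of the same kind as those of $v'$.

By Carath\'eodory's theorem, $v-f_0$ is a sum of $O(1)$ terms $g_i\eps''$ with $\eps''\in\A_{p+1}$ and $|\eps''|=O(n+1)$. Replace each $\eps''$ by a nearby point of $\Lambda\cap\A_{p+1}$. The remainder lies in $\Lambda$, and the induction hypothesis applies to it.
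\end{proof}

\begin{lemma}\label{step}
For $j\ge1$, $P_j(k,\ell)$ implies $P_{j+1}(k,k\ell)$.
\end{lemma}

\begin{proof}
Let $\rho(x)=O(k\ell)$. Cutting a coarse geodesic, write $x=x_1\cdots x_k$ with $\rho(x_i)=O(\ell)$ and $\sum\rho(x_i)\le\rho(x)+O(k)$. By hypothesis $x_i=y_ie_i$, where $y_i\in H$, $e_i\in H\cap N^{(j)}$, $|e_i|_\ell=O(1/k)$ and
$$\sum\rho'(y_i)\le\rho(x)+O(\ell).$$
By \eqref{collect}, $x=Eh_k$ with $E=\prod h_ie_ih_i^{-1}$. By \eqref{scale}, \eqref{bch} and \eqref{guiv}, $|E|_{k\ell}=O(1/k)$. Joining consecutive $h_i$ by coarse $\rho'$-geodesics, we get a chain $g_0,\dots,g_n$ with bounded increments which passes through all the $h_i$, with $n=O(k\ell)$.

Denote images in $\A$ by a bar. We have $\bar E=\sum h_i\bar e_i=\sum\lambda_ih_i\bar e_i$, with $0\le\lambda_i\le k$ and $O(1)$ non-zero terms. Note that $|\lambda_ie_i|_\ell=O(1)$. For each non-zero term, choose $f_i\in H\cap N^{(j)}$ which differs from $\lambda_ie_i$ by a bounded right factor. Then $|f_i|_\ell=O(1)$.

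Lemma \ref{round} applies to $\bar E-\sum h_i\bar f_i$. It writes this vector as a sum of $O(1)$ terms $g_t\bar f$ with $\bar f\in\Lambda$ and $|\bar f|=O(k\ell)=O(\ell^2)$. Lift each $\bar f$ to $N^{(j)}$ by a linear section, and then multiply by a bounded element of $N^{(j+1)}$ to land in $H$. As $N^{(j)}\subset N^{(1)}$, the resulting element $f$ satisfies $|f|_\ell=O(1)$ by \eqref{scale}.

We now have $O(1)$ pairs $(g,f)$, with $g$ on the chain, $f\in H\cap N^{(j)}$, $|f|_\ell=O(1)$ and $\bar E=\sum g\bar f$. Insert each $f$ in the chain at the point $g$. The new chain ends at
$$y=\Big(\prod gfg^{-1}\Big)h_k\in H\cap xN^{(j+1)}.$$
Each insertion costs $O(\ell)$ by \eqref{guiv}, so $\rho'(y)\le\rho(x)+O(\ell)$. Since $|f|_{k\ell}=O(1/k)$ for each $f$, \eqref{bch} gives $|y^{-1}x|_{k\ell}=O(1/k)$.
\end{proof}

To start the induction we use a theorem of B\'ar\'any and Grinberg \cite{BG}. Let $V_1,\dots,V_n$ be subsets of the unit ball of a normed space of dimension $m$, each containing $0$ in its convex hull. Then one can choose $v_i\in V_i$ so that all the partial sums $v_1+\dots+v_i$ have norm at most $2m$.

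\begin{lemma}\label{base}
Let $\rho,\rho'$ be the restrictions to $H$ of word metrics on closed subgroups containing $H$, with generating sets $\Omega,\Omega'$. If $\pi_1(\Omega)$ and $\pi_1(\Omega')$ have the same convex hull, then $P_1(k,k)$ holds.
\end{lemma}

\begin{proof}
Write $x=\omega_1\cdots\omega_n$ with $\omega_i\in\Omega$ and $n=\rho(x)=O(k)$. Choose $\omega_i'\in\Omega'$ so that the elements $c_i=\sum_{t\le i}(\pi_1(\omega_t)-\pi_1(\omega'_t))$ of $m_1$ are bounded. Then $c_{i-1}\omega_ic_i^{-1}=\omega_i'e_i$ with $e_i\in N^{(1)}$ bounded, so that $|e_i|_k=O(k^{-2})$.

Put $y'=\omega_1'\cdots\omega'_nc_n$. By \eqref{collect} and \eqref{bch}, $y'\in xN^{(1)}$ and $|y'^{-1}x|_k=O(1/k)$. Multiplying $y'$ on the right by a bounded element of $N^{(1)}$, we get $y\in H\cap xN^{(1)}$. It satisfies the same estimate, and $\rho'(y)\le n+O(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
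Suppose that $\rho$ is a word metric. The metric $\lceil d\rceil$ is the word metric on $N$ defined by the unit ball of $d$, and this ball projects onto the unit ball of the limit norm. So Lemma \ref{base} applies to $\rho$ and $\lceil d\rceil$, in either order. Lemma \ref{step} then gives $P_s(k,k^s)$, in which necessarily $y=x$. Taking $k=\lceil(1+d(e,x))^{1/s}\rceil$ proves the first assertion.

Now let $\rho$ be coarsely geodesic. The quotient pseudodistance on $\pi_1(H)$ is coarsely geodesic too, since nearly shortest lifts have coarse geodesics that project to coarse geodesics. Burago's theorem \cite{Bu}, in the form recalled in \cite[\S8]{Br}, says that it is at bounded distance from the limit norm. So is the quotient of $d|_H$.

Let $\rho'=d|_H$ and $\rho(x)=O(k^2)$. Cut $x$ into $k$ pieces $x_i$ of length $O(k)$. We can write $x_i=y_ie_i$ with $e_i\in H\cap N^{(1)}$ and $\rho'(y_i)\le\rho(x_i)+O(1)$. Then $|e_i|_k=O(1)$, hence $|e_i|_{k^2}=O(k^{-2})$. By \eqref{collect} and \eqref{bch}, the element $y=y_1\cdots y_k$ shows that $P_1(k,k^2)$ holds. The same is true with $\rho$ and $\rho'$ exchanged. Lemma \ref{step} gives $P_s(k,k^{s+1})$, and the second assertion follows. \qed

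\section{Optimality of the exponent}

We prove Theorem \ref{sharp}. The case $s=2$ is the example of \cite[\S8.3]{Br}, so we assume $s\ge3$ and $\kappa<1$.

\subsection{The group}
Along a path $(x,y,v)$ starting at $0\in\R^3$, write $If=\int f\,dv$ for the primitive of a function $f$, and put $w=\int x\,dy$. Given integers $m_3,\dots,m_s$, define
$$f_2=(Ix,\ w-v),\qquad E_j=I^{m_j}f_{j-1},\qquad f_j=I|E_j|^2\quad(3\le j\le s).$$
These quantities solve a triangular polynomial system, whose variables we arrange in $s$ blocks. The first block is $(x,y,v)$. The second consists of $w$, $Ix$ and the $I^if_2$ with $1\le i\le m_3$. For $j\ge3$, the $j$-th block consists of the $I^if_j$ with $0\le i\le m_{j+1}$, where $m_{s+1}=0$.

The system is driven by three vector fields $X=\partial_x$, $Y=\partial_y+x\partial_w$ and $V=\partial_v+\cdots$. They generate a nilpotent Lie algebra, because they lower a suitable weighted degree. Put $Z=[X,Y]=\partial_w$.

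Each block $F$ after the first satisfies $dF=\nu F\,dv+\omega$, where $\nu$ is a nilpotent matrix and $\omega$ is a form in $dx,dy,dv$ with coefficients depending on earlier blocks. Replace $F$ by $e^{-v\nu}F$. Then the components of $X,Y,V$ in each block depend only on earlier blocks. So the Lie algebra has derived length at most $s$.

Let $\n$ be free on $X,Y,V$ among Lie algebras of derived length at most $s$ and class at most $r$, with $r$ large. It is stratified, it has derived length $s$, and $N$ acts on the variables above. Let $\Omega$ consist of $e$ and the exponentials of $\pm X,\pm Y,\pm V,\pm(V+Z)$. It generates a lattice, and the limit norm is the $\ell^1$ norm. The element $g_n=\exp n(V+Z)$ has word length $n$. Along the orbit of the origin under $V+Z$ we have $x=y=0$ and $w=v$, and all the $I^if_j$ vanish.

\subsection{The lower bound}
Put
$$\eta=n^{-(1+(s-1)\kappa)/s},\qquad \ell_1=\eta^{-1},\qquad \ell_j=\ell_{j-1}\eta^{-1}n^{-\kappa}.$$
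Then $\ell_s=n$, the ratios $\ell_j/\ell_{j-1}$ tend to infinity, and $\eta n\ge n^{1-1/s-\kappa}$.

Suppose that $d(e,g_n)<n+\eta n$. Take a piecewise linear horizontal path from $e$ to $g_n$ of length less than $n+\eta n$. Extend it at both ends along $V+Z$, so that $v$ goes from $-n$ to $2n$. The \emph{excess} $\ex(J)$ of an interval $J\subset[-n,2n]$ is the $\ell^1$-length, in the variables $(x,y,v)$, of the part of the path with $v$ interior to $J$, minus $|J|$. It is non-negative and superadditive, and it is at most $\eta n$.

Fix a smooth function $0\le\chi\le1$, equal to $1$ on $[\frac14,\frac34]$ and supported in $[\frac18,\frac78]$. Let $\chi_J$ be its rescaling to $J$.

\begin{lemma}\label{window}
The $m_j$ can be chosen so that the following holds for each $A\ge1$ and all large $n$. Let $J\subset[0,n]$ have length $\ell_j$, where $2\le j\le s$, or let $j=s$ and $J=[-n,2n]$. If $\ex(J)\le A\eta\ell_j$, then $\big|\int\chi_J(v)\,df_j\big|\ge1$.
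\end{lemma}

\begin{proof}
Put $\Delta=A\eta\ell_j=o(\ell_j)$. Between two visits to a level $v\in\operatorname{supp}\chi_J$, the path stays within $\Delta$ of that level. Otherwise an interval of levels of length $\Delta$ in $J$ would be crossed three times.

Let $j=2$, so that $\Delta\ge1$ and $\Delta^2=o(\ell_2)$. Between the first and the last visit to $\operatorname{supp}\chi_J$, the variations of $x$ and $y$ are at most $\Delta$. If $|x|\le10\Delta$ throughout, then $|\int\chi_J\,d(w-v)|\ge\ell_2/2-10\Delta^2$. If not, then $|\int\chi_J\,x\,dv|\ge5\Delta\ell_2-\Delta(\ell_2+\Delta)$. Both bounds exceed $1$.

Let $j\ge3$, and write $m=m_j$, $E=E_j$, $\ell=\ell_{j-1}$. Thus $\Delta=A\ell n^{-\kappa}$. The total variation of $f_{j-1}$ is at most $n^C$, where $C$ depends only on the earlier $m_i$. Choose $m$ with $m\kappa>C+2$.

Almost every level $v$ is crossed at times $t_1<\dots<t_{2k+1}$, alternately upwards and downwards. Put $\bar E(v)=E(t_1)$. Taylor's formula gives
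$$E(t_{i+1})-E(t_i)=\frac1{m!}\int_{t_i}^{t_{i+1}}(v-v(t))^m\,df_{j-1}(t).$$
So for $v\in\operatorname{supp}\chi_J$ we have $\sum_i|E(t_{i+1})-E(t_i)|\le\Delta^mn^C\le\theta:=\ell^mn^{-2}$. It follows that
\begin{equation}\label{cross}
\Big|\sum_i(-1)^{i+1}E(t_i)\Big|\le|\bar E|+\theta,\qquad \sum_i(-1)^{i+1}|E(t_i)|^2\ge\tfrac12|\bar E|^2-4\theta^2.
\end{equation}

By averaging, the middle third of $J$ contains an interval $J'$ of length $\ell$ with $\ex(J')\le4A\eta\ell$. The induction hypothesis and $m+1$ integrations by parts give
$$1\le\Big|\int\chi_{J'}\,df_{j-1}\Big|=\Big|\int\chi_{J'}^{(m+1)}(v)\,E\,dv\Big|\le O(\ell^{-m-1})\int_{J'}(|\bar E|+\theta)\,dv.$$
Hence $\int_{J'}|\bar E|^2\ge c\,\ell^{2m+1}$ for some constant $c>0$. By \eqref{cross},
$$\int\chi_J\,df_j\ge \tfrac c2\ell^{2m+1}-12n\theta^2\ge1.\qedhere$$
\end{proof}

Apply the lemma to $J=[-n,2n]$. The function $\chi_J$ equals $1$ on the original path, and $df_s=0$ on the two extensions. Since $f_s$ vanishes at both ends, $\int\chi_J\,df_s=0$. This contradiction proves Theorem \ref{sharp}. \qed

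\section{A Carnot group with a rough sphere}

\begin{proposition}\label{key}
Let $K\ge5$ be an integer. There are a Carnot group $G$ defined over $\mathbb Q$, of derived length at most $3$ and class $r=O(K^{15})$, a rational polyhedral norm on its first stratum, and a rational vector $Z$ in its last stratum, with the following property. Let $\cB(t)$ be the closed ball of radius $t$. There is $c>0$ such that for all small $\sigma>0$, with $\eps=\sigma^{K-1}$,
$$\vol\Big(\cB(9-\sigma)\exp([-\eps,\eps]Z)\ \setminus\ \cB(9+\sigma)\Big)\ge c\,\sigma^{34}.$$
\end{proposition}

\subsection{Outline of the proof}
We single out a region near the sphere, of volume about $\sigma^{33}$. A short path which ends there must follow a fixed program, up to an error $O(\sigma)$. It first winds around the cells of a small planar grid. The winding numbers are recorded, with error $O(\sigma^K)$, by integrals of forms which are closed to high order along the grid. They are next multiplied into other coordinates. Finally the path moves freely, so that the integrals themselves can take arbitrary values at the endpoint.

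In this region the ball is a union of plates, indexed by the winding numbers. The plates have thickness $O(\sigma^K)$ in the direction $Z$, and their codimension depends only on $K$. With enough cells, we can adjust the mesh so that the plates are essentially disjoint and yet have large total volume. Thickening them by $\eps$ then adds a large volume.

In this section, constants depend only on $K$. In particular they do not depend on $\sigma$ or on the mesh $a\in(0,1]$.

\subsection{Construction of the group}
Put
$$M=K^4(K+1)^2,\quad B=15K^2M^2,\quad L=B^2,\quad h=7K(B+1),\quad D=2h+7K.$$
Let $E=\R^5$, with coordinates $x,y,u,v_1,v_2$, and let $R=\R[x,y,u,v_1,v_2,b]$. The extra variable $b$ is a parameter, and derivatives are always taken along $E$. For $f\in R$ and $z\in E$, we write $f^z$ for the translate $f(\cdot+z,b)$, and $f(z,a)$ for the value at $z$ with $b=a$.

\medskip
\noindent\emph{The grid.} Let $\Psi=\prod_{k=0}^B(x-kb)(y-kb)$. For $b=a$, its zero set in the $(x,y)$-plane is a grid with $L$ bounded cells
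$$\big((i-1)a,ia\big)\times\big((j-1)a,ja\big),\qquad\alpha=(i,j)\in\{1,\dots,B\}^2.$$
By Hermite interpolation there are rational homogeneous polynomials $\phi_i(t,b)$ of degree $h$ with
\begin{equation}\label{hermite}
\phi_i\equiv \mathbf 1_{k\ge i}\,b^h\pmod{(t-kb)^{7K}}\qquad(0\le k\le B).
\end{equation}
Put $\eta_\alpha=-\partial_x\phi_i(x,b)\,\phi_j(y,b)$. It has degree $2h-1$ and is divisible by $y^{7K}$. We have $d(\eta_\alpha dx)=\omega_\alpha\,dx\wedge dy$, where $\omega_\alpha=\partial_x\phi_i(x,b)\,\partial_y\phi_j(y,b)$ is divisible by $\Psi^{6K}$.

\medskip
\noindent\emph{Three spaces of polynomials.} Let $\cM$ be the space of polynomials in $x,b,v_1,v_2$ of degree at most $2h+2K$ in $(x,b)$, and at most $K$ in each $v_i$. Call a polynomial \emph{basic} if it has degree $D$ and has the form $u^iy^jg$, where $i\ge K$, $g\in\cM$ is homogeneous, and
\begin{equation}\label{basic}
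j\ge K,\qquad\text{or}\qquad v_1^Kx^K\mid g,\qquad\text{or}\qquad v_2^K(x-b)^K\mid g.
\end{equation}
We define three graded spaces which are stable under derivation.
\begin{itemize}
\item $\cP$ is spanned by the basic polynomials and their derivatives of all orders.
\item $\cW$ is spanned by the monomials of degree at most $7K$ which have degree at most $2K$ in $(x,b)$, and at most $K$ in each of $y,v_1,v_2$.
\item $\cQ$ consists of the polynomials in $x,y,u,b$ of degree at most $\deg\Psi^2$.
\end{itemize}
Let $\cP_1,\cW_1,\cQ_1$ be their parts of top degree. They generate the three spaces under derivation. Every element of $\cW_1$ is divisible by $u^{2K}$.

We have $\eta_\alpha\cW\subset\cP$. Indeed, each monomial of such a product has degree less than $D$ and equals $u^iy^jg$, with $j\ge K$, $g\in\cM$ and $j+\deg g\le D-K$. So it is a multiple of a $u$-derivative of a basic polynomial.

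\medskip
\noindent\emph{The group.} Let $A=\cP\oplus\cW^L\oplus\cQ$. Let a vector $z\in E$ act on $A$ by
$$z\cdot(p,w,q)=\Big(\partial_zp+x(z)\sum_\alpha\eta_\alpha w_\alpha,\ \partial_zw,\ \partial_zq\Big).$$
Grade $A$ by giving weight $1$ to the parts of top degree, the weight going up by one when the degree goes down by one. These operators raise the weight by one. They generate a metabelian Lie algebra, in which the directions $u,v_1,v_2$ are central.

Hence $A$ is a module over $\mathsf B$, the product of $\R^3$ with the free metabelian nilpotent Lie group of class $D$ on the directions $x,y$. The first stratum of $\mathsf B$ is $E$.

Let $\mathsf C$ be the product of $E^4$, with coordinates $\xi_1,\xi_3,\xi_5,\xi_7$, and the $2$-step group $\R^9\times\R$ with law
$$(t,o)(t',o')=\Big(t+t',\ o+o'+\sum_{j<k}t_kt'_j\Big).$$
Its homogeneous dimension is $31$. We set
$$G=\mathsf C\times(A\rtimes\mathsf B).$$
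This is a rational stratified group of derived length at most $3$ and class $r=D+1=O(K^{15})$. We take for $Z$ the constant polynomial $1\in\cP$. Points of $G$ are written $(\mathbf c,\beta,p,w,q)$, and Haar measure is the product measure.

A horizontal path is given by controls $\dot t_k$, $\dot\xi_k$, $\dot z\in E$, $f\in\cP_1$, $\theta\in\cW_1^L$ and $\psi\in\cQ_1$, which are functions of the time $\tau$. Put $Y_\alpha(\tau)=\int_0^\tau\eta_\alpha^{z}\,dx\in R$. At time $\tau$, the $\mathsf B$-component of the path acts on $A$ by $(p,w,q)\mapsto(p^z+\sum Y_\alpha w_\alpha^z,w^z,q^z)$, as one checks by differentiating. So the endpoint satisfies $o=\sum_{j<k}\int t_k\,dt_j$ and
\begin{equation}\label{endpoint}
p=\int\Big(f^z+\sum_\alpha Y_\alpha\theta_\alpha^z\Big)d\tau,\qquad w_\alpha=\int\theta_\alpha^z\,d\tau,\qquad q=\int\psi^z\,d\tau.
\end{equation}

\medskip
\noindent\emph{The norm.} We define nine polytopes $\Pi_1,\dots,\Pi_9$ in the first stratum, called \emph{modes}. Unit cubes refer to fixed rational bases. In mode $k$ we have $\dot t_j=\delta_{jk}$. If $k$ is even, all other controls vanish. If $k$ is odd, then $f$ and $\theta$ range over their unit cubes, $\dot z$ ranges over the unit cube of a coordinate subspace $E_k$, and $\dot\xi_j=\delta_{jk}\dot z$. In mode $1$ we impose $\psi=\Psi^2$. In the other odd modes, $\psi$ ranges over the unit cube of $\cQ_1\cap I_k$ for an ideal $I_k$. The data are:
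$$\begin{array}{c|ccccc}
k&1&3&5&7&9\\ \hline
\text{directions in }E_k&x,y&u,v_1&x&u,v_2&x,y,v_1,v_2\\
I_k& &(x,y)&0&(x-b)&(u)
\end{array}$$
Let $\Pi_0$ be a rational cube centered at $0$ in the first stratum, on which $\sum\dot t_k\le\frac12$. The unit ball of our norm is the convex hull of $\Pi_0$ and the $\pm\Pi_k$.

\subsection{Preliminary lemmas}
Let $F$ be the algebra
$$F=\R[x,x',y,u,v_1,v_2]/(x^K,x'^K,y^K,u^K,v_1^{K+1},v_2^{K+1}),$$
which has dimension $M$. Let $\pi=\pi_a:R\to F$ be the homomorphism sending $b$ to $a+x-x'$ and each other variable to itself. The constant term of $\pi(f^z)$ is $f(z,a)$. Put $\upsilon=\pi(b^{2h})$. Then $\upsilon=O(a)$, and multiplication by $\upsilon$ has determinant $a^{2hM}$.

Let $\cP^0$ be spanned by the $u^iy^jg$ with $i,j<K$ and $g\in\cM$. It is contained in $\cP$. The map $\pi_a$ sends both $\cP^0$ and $\cW$ onto $F$, for every $a\in[0,1]$. So it has sections which are bounded uniformly in $a$.

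Let $e_x$ be the unit vector in the direction $x$, and put $z_3=z_9=0$, $z_7=ae_x$. For $k=3,7,9$, let $\Sigma_k=z_k+E_k$. Fix a small grid $\cD=\delta_0\{0,\dots,D\}^5\subset E$, and put
$$\cZ_k^0=z_k+(\cD\cap E_k),\qquad\cZ_k=\cZ_k^0+\sigma\cD,\qquad\cZ=\cZ_3\cup\cZ_7\cup\cZ_9.$$
By Lagrange interpolation, if $\deg f\le D$, then every derivative of $f^{z_k}$ along $E_k$ is a fixed linear combination of the $f^z$ with $z\in\cZ_k^0$.

Let $T\subset F$ be the convex hull of the $\pi(f^z)$, for $z\in\cZ$ and $f$ in the unit cube of $\cP_1$. It is symmetric and bounded, and it depends continuously on $a$. It will be the cross-section of a plate.

\begin{lemma}\label{body}
\textup{(a)} If $f\in\cP_1$ and $z$ are bounded, and $z$ is within $O(\sigma)$ of $\Sigma_3\cup\Sigma_7\cup\Sigma_9$, then $\pi(f^z)\in O(1)\,T$.

\textup{(b)} The constant term of every element of $T$ is $O(\sigma^K)$.

\textup{(c)} $T$ contains a ball of radius $c\sigma^K$ about $0$, for some $c>0$.
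\end{lemma}

\begin{proof}
For (a), write $z=z_k+z'+\sigma z''$ with $z'\in E_k$ and $z''$ bounded, and interpolate in $z'$ and $z''$.

For (b), we check that a basic polynomial, with $b=a$, vanishes to order $K$ on each $\Sigma_k$. On $\Sigma_9$ we have $u=0$. On $\Sigma_3$ we have $y=x=v_2=0$, and on $\Sigma_7$ we have $y=v_1=x-a=0$. So the claim follows from \eqref{basic}.

For (c), take a basic polynomial $f=u^*y^Kg$. Here and below, $*$ denotes the exponent which makes the degree $D$. Interpolating in the directions $u$ and $\sigma y$, we see that $\sigma^{K-j}u^iy^jg$ is a bounded combination of the $f^z$ with $z\in\cZ_3$, for all $i,j<K$. Now use $\pi(\cP^0)=F$.
\end{proof}

The next lemma shows that the plates have unit size in all other directions, however large $\dim A$ may be.

\begin{lemma}\label{span}
\textup{(a)} If $p\in\cP$, $|p|\le1$ and $\pi(p)\in T$, then $p=\sum_{z\in\cZ}(f_z)^z$ with $f_z\in\cP_1$ bounded.

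\textup{(b)} If $w\in\cW$ and $|w|\le1$, then $w=\sum_{z\in\cZ_3^0}(\theta_z)^z$ with $\theta_z\in\cW_1$ bounded.

\textup{(c)} If $q\in\cQ$, $|q|\le1$ and $|q(0,a)|\le\sigma$, then $q=\sum_{k=3,7,9}\sum_{z\in\cZ_k}(\psi_{k,z})^z$ with $\psi_{k,z}\in\cQ_1\cap I_k$ bounded.
\end{lemma}

\begin{proof}
(a) By the definition of $T$, we may subtract such a sum and assume that $p$ is bounded and $\pi(p)=0$. It suffices to write $p$ as a bounded combination of derivatives along $E_k$ of polynomials $f^{z_k}$, with $f$ basic.

The space $\cP$ is spanned by the elements $u^{i'}y^{j'}\partial g$, where $u^iy^jg$ is basic, $i'\le i$, $j'\le j$, and $\partial$ is a derivative of any order in $x,v_1,v_2$. If $i'\ge K$, this element is a multiple of a derivative along $E_9$ of the basic polynomial $u^{i'}y^{j+i-i'}g$. If $i'<K\le j'$, it is a multiple of a $u$-derivative of the basic polynomial $u^*y^{j'}\partial g$. These two kinds of elements do not depend on $a$, and they span a complement of $\cP^0$ contained in $\ker\pi$. So we may assume $p\in\cP^0\cap\ker\pi$.

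The space $\cP^0$ has the basis
$$u^iy^jv_1^kv_2^l\,x^m(x-b+a)^{m'}\qquad(i,j<K,\quad k,l\le K,\quad m+m'\le2h+2K),$$
in which $p$ has bounded coordinates. The elements with $m,m'<K$ map to a basis of $F$, and the others map to $0$. If $m\ge K$, the element is a bounded combination of derivatives in $u,v_1$ of basic polynomials $u^*y^jv_1^Kv_2^lx^Kg_0(x,b)$. If $m'\ge K$, it is the translate by $z_7$ of $u^iy^jv_1^kv_2^l(x-a)^m(x-b)^{m'}$. The latter is a bounded combination of derivatives in $u,v_2$ of basic polynomials $u^*y^jv_1^kv_2^K(x-b)^Kg_0(x,b)$.

(b) The $u$-derivatives of $\cW_1$ span $\cW$.

(c) Let $N_0=\deg\Psi^2$. The polynomial $xu^{N_0-1}\in I_3$ takes the value $\sigma\delta_0^{N_0}$ at a point of $\cZ_3$. Subtracting a bounded multiple of the corresponding translate, we may assume $q(0,a)=0$. Then
$$q=xq_1+yq_2+(x-b+a)q_3+uq_4,$$
where the $q_i\in\cQ$ are bounded and have degree less than $N_0$. The first two terms are combinations of $u$-derivatives of $\cQ_1\cap I_3$. The third is the translate by $z_7$ of a combination of $u$-derivatives of $\cQ_1\cap I_7$. The fourth is a combination of $x$-derivatives of $\cQ_1\cap I_9$.
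\end{proof}

From now on we assume that
\begin{equation}\label{regime}
a\ \text{ is small and }\ \sigma\le a^{7(B+1)}.
\end{equation}

\begin{lemma}[Winding numbers]\label{wind}
Let $\gamma$ be a closed curve of bounded length through $0$ in the $(x,y)$-plane, along which $\Psi(\cdot,a)=O(\sigma^{1/3})$. Let $n_\alpha$ be its winding number about the center of the cell $\alpha$. Then $n_\alpha=O(1/a)$ and
$$\pi\Big(\oint_\gamma\eta_\alpha^z\,dx\Big)=n_\alpha\upsilon+O(\sigma^K).$$
There is no error term if $\gamma$ lies in the grid.
\end{lemma}

\begin{proof}
Let $U=\{|\Psi(\cdot,a)|>C\sigma^{1/3}\}$, with $C$ chosen so that $U$ misses $\gamma$. The function $\log|\Psi(\cdot,a)|$ is concave on each component of the complement of the grid. So $U$ meets each component in a convex set. This set is unbounded if the component is unbounded. In a bounded cell it contains the central disc of radius $a/4$, by \eqref{regime}.

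It follows that $n_\alpha=O(1/a)$, and that the winding number function $W$ of $\gamma$ agrees on $U$ with $W_0=\sum n_\alpha\mathbf 1_{\text{cell }\alpha}$. Both functions have bounded support and bounded $L^1$ norm. For $W$, use $|W(z)|\le\int|d\gamma|/|\gamma-z|$.

By Green's formula, $\oint\eta_\alpha^z\,dx=\iint W(z)\,\omega_\alpha^z\,dz$. The ideal $\mathfrak m=(x,x',y)$ of $F$ satisfies $\mathfrak m^{3K}=0$, and $\pi(\Psi^z)\in\Psi(z,a)+\mathfrak m$. As $\Psi^{6K}$ divides $\omega_\alpha$, we get $\pi(\omega_\alpha^z)=O(\sigma^K)$ for bounded $z\notin U$. So we may replace $W$ by $W_0$. If $\gamma$ lies in the grid, then $W=W_0$ almost everywhere.

Finally $\pi(x+ka-kb)$ and $\pi(y+ka-kb)$ lie in $\mathfrak m$. By \eqref{hermite}, the integral of $\pi(\omega_\alpha^z)$ over a cell $\alpha'$ is $\upsilon$ if $\alpha'=\alpha$, and $0$ otherwise.
\end{proof}

\subsection{The ball is a union of plates}
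Consider the following conditions on $(\mathbf c,\beta,q)$:
\begin{equation}\label{region}
\begin{gathered}
t_k=1+O(\sigma),\qquad o=O(\sigma),\qquad q(0,a)=O(\sigma),\\
(\xi_1,\xi_3,\xi_5,\xi_7)=(0,0,ae_x,0)+O(\sigma).
\end{gathered}
\end{equation}
For $\mathbf n\in\Z^L$ and $w\in\cW^L$, put $\Phi(\mathbf n,w)=\upsilon\sum_\alpha n_\alpha\pi(w_\alpha)\in F$.

\begin{lemma}[Outer bound]\label{outer}
If $(\mathbf c,\beta,p,w,q)\in\cB(9+\sigma)$ satisfies \eqref{region}, then $\pi(p)\in\Phi(\mathbf n,w)+O(1)\,T$ for some $\mathbf n\in\Z^L$ with $|\mathbf n|=O(1/a)$.
\end{lemma}

\begin{proof}
Take a path to this point, defined on $[0,9+\sigma]$, with control in the unit ball. Write the control as a measurable convex combination, with weight $\mu_k(\tau)$ on $\Pi_k$ for $1\le k\le9$, and weight $\mu_0(\tau)$ on the convex hull of $\Pi_0$ and the $-\Pi_k$.

Since $\sum\dot t_k\le1-\mu_0/2$, we have $\int\mu_0=O(\sigma)$. So $t_k$ differs from the increasing function $\nu_k(\tau)=\int_0^\tau\mu_k$ by a function of total variation $O(\sigma)$. The condition on $o$ then gives $\int\nu_k\,d\nu_j=O(\sigma)$ for all $j<k$.

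For even $k$, choose $\tau_k$ with $\nu_k(\tau_k)=\frac12$. The last estimate shows that the modes $j<k$ have total weight $O(\sigma)$ after $\tau_k$, and the modes $j>k$ have total weight $O(\sigma)$ before $\tau_k$. In particular $\tau_2<\tau_4<\tau_6<\tau_8$. These times cut $[0,9+\sigma]$ into consecutive intervals $J_1,J_3,J_5,J_7,J_9$, and each odd mode $k$ has total weight $O(\sigma)$ outside $J_k$.

So for $k\le7$, the displacement of $z$ during $J_k$ is $\xi_k+O(\sigma)$. By \eqref{region}, on the five intervals $z$ stays within $O(\sigma)$ of
$$E_1,\quad\Sigma_3,\quad E_5,\quad\Sigma_7,\quad\Sigma_9$$
respectively. As $E_1,E_5\subset\Sigma_9$, Lemma \ref{body}(a) gives $\int\pi(f^z)\,d\tau\in O(1)\,T$.

For $k=3,7,9$, the ideal $I_k$ vanishes on $\Sigma_k$ when $b=a$. Therefore
$$q(0,a)=\int\mu_1\Psi(z,a)^2\,d\tau+O(\sigma),$$
and the integral is $O(\sigma)$. It follows that $\int_{J_1}\Psi(z,a)^2|\dot z|\,d\tau=O(\sigma)$. Since $\Psi(0,a)=0$, we get $\Psi(z,a)^3=O(\sigma)$ on $J_1$.

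Close up the planar projection of $z|_{J_1}$ by a segment of length $O(\sigma)$, and let $\mathbf n$ be given by Lemma \ref{wind}. On this segment, and during $[\tau_2,\tau_8]$, we have $y=O(\sigma)$. Hence $\pi(\eta_\alpha^z)=O(\sigma^K)$ there, because $y^{7K}$ divides $\eta_\alpha$. So
$$\pi(Y_\alpha(\tau))=n_\alpha\upsilon+O(\sigma^K)\qquad\text{for }\tau\in[\tau_2,\tau_8].$$
At all other times $u=O(\sigma)$. Then $\pi(\theta_\alpha^z)=O(\sigma^K)$, because $u^{2K}$ divides $\theta_\alpha$, while $Y_\alpha$ and $n_\alpha\upsilon$ are bounded. By \eqref{endpoint},
$$\pi(p)-\Phi(\mathbf n,w)=\int\pi(f^z)\,d\tau+\sum_\alpha\int\big(\pi(Y_\alpha)-n_\alpha\upsilon\big)\pi(\theta_\alpha^z)\,d\tau.$$
The last sum is $O(\sigma^K)$, and we conclude by Lemma \ref{body}(c).
\end{proof}

\begin{lemma}[Inner bound]\label{inner}
There are $c_1>0$ and a set $\mathcal R$ of triples $(\mathbf c,\beta,q)$ satisfying \eqref{region}, of measure at least a constant times $\sigma^{33}$, with the following property. If $(\mathbf c,\beta,q)\in\mathcal R$, $|w|\le c_1$, $|p|\le c_1$, and $\pi(p)\in\Phi(\mathbf n,w)+c_1T$ for some $\mathbf n\in\Z^L\cap[0,c_1/a]^L$, then $(\mathbf c,\beta,p,w,q)\in\cB(9-\sigma)$.
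\end{lemma}

\begin{proof}
We use the modes $1,\dots,9$ in this order, each for a time $1-C_0\sigma$. We also insert a bounded number of \emph{short moves}, of length $O(\sigma)$, in which only the control $\dot z$ is non-zero. The controls $f,\theta,\psi$ vanish unless stated otherwise, except that $\psi=\Psi^2$ in mode $1$.

In mode $1$, follow a closed curve in the grid, within $O(a)$ of $0$, with winding numbers $\mathbf n$. Its length is $O(c_1+a)$. Afterwards $Y_\alpha$ is bounded, and $\pi(Y_\alpha)=n_\alpha\upsilon$ by Lemma \ref{wind}. The contribution of this mode to $q$ is $\Psi^2+O(a)$, and it vanishes at $(0,a)$. In mode $5$, move from $0$ to $ae_x$.

In mode $k=3,7,9$, visit all the points of $\cZ_k^0$, and in modes $3$ and $7$ return to $z_k$. From each of these points, reach the nearby points of $\cZ_k$ by short moves, each of which is later retraced. At every point of $\cZ_k$, rest for a fixed positive time while staying in mode $k$. We choose this time, $\delta_0$ and $c_1$ so small that the rests last at most $\frac14$ in total, and all the motion of $z$ so far has length at most $\frac18$.

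During the rests we use constant controls $f,\theta,\psi$. By Lemma \ref{span}(b), the controls $\theta$ at the points of $\cZ_3^0$ produce $w$. At these points $Y_\alpha$ has the value it had after mode $1$, so they contribute $\sum Y_\alpha w_\alpha$ to $p$. The difference $p-\sum Y_\alpha w_\alpha$ is $O(c_1)$, and its image under $\pi$ lies in $c_1T$. By Lemma \ref{span}(a), the controls $f$ produce it. By Lemma \ref{span}(c), the controls $\psi$ produce any $q$ with
$$|q-\Psi^2|\le c_1,\qquad|q(0,a)|\le c_1\sigma.$$
All these controls are $O(c_1+a)$, so they lie in the unit cubes.

At least a time $\frac12$ remains in mode $9$. Write $\mathsf B=\mathsf B'\times\R$, where the last factor is the direction $u$. The remaining time suffices to reach any point in a fixed neighborhood of the identity of $\mathsf B'$. A last short move gives $u$ any value in $[-\sigma,\sigma]$. Finally we multiply by any element of the ball of radius $\sigma$ in the direct factor $\mathsf C$.

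The total length is $9(1-C_0\sigma)+O(\sigma)$, which is at most $9-\sigma$ if $C_0$ is large. The attainable values of $\mathbf c$, $\beta$ and $q$ satisfy \eqref{region}. They fill sets of measure comparable to $\sigma^{31}$, $\sigma$ and $\sigma$, which do not depend on $p,w,\mathbf n$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}\label{count}
Fix a constant $c_2$ much smaller than $c_1$, and put
$$T'=c_2T+[-\eps,\eps]\cdot1\subset F.$$
By Lemma \ref{body}(b), every line parallel to $1$ meets $T$ in a segment of length $O(\sigma^K)$. Together with Lemma \ref{body}(c), this gives
\begin{equation}\label{volumes}
\vol T=O(\sigma)\vol T',\qquad c\,\sigma^{KM}\le\vol T'=O(\eps).
\end{equation}
These estimates hold for all $a\in(0,1]$. Let $c_3$ be a small constant. For small $\sigma$, continuity provides $a\in(0,1)$ with
\begin{equation}\label{tune}
a^{-L}\vol T'=c_3\,a^{2hM}.
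\end{equation}
By \eqref{volumes}, $a\to0$ as $\sigma\to0$, and $a^L\ge c\,\sigma^{KM}$. Our choice of $B$ ensures that $L\ge2hKM^2$. Hence
\begin{equation}\label{loss}
a^{2hM}\ge c\,\sigma.
\end{equation}
Also $\sigma^{K-1}\geq c\,a^{L+2hM}$ by \eqref{volumes}, but we need the opposite kind of bound for \eqref{regime}. It follows from \eqref{loss}, which gives $\sigma=O(a^{2hM})$.

Let $w$ be uniformly distributed in the ball of radius $c_2$ of $\cW^L$, taken to be a product of balls of $\cW$. The $\pi(w_\alpha)$ are independent and have bounded densities. So for every non-zero $\mathbf m\in\Z^L$, the vector $\Phi(\mathbf m,w)$ has a density which is $O(a^{-2hM})$. Consequently
$$\mathbb E\,\vol\big(T'\cap(\Phi(\mathbf m,w)+T')\big)=O(a^{-2hM})(\vol T')^2.$$
Let $U_w$ be the union of the sets $\Phi(\mathbf n,w)+T'$ over $\mathbf n\in\Z^L\cap[0,c_2/a]^L$. The number $n_0$ of these sets is comparable to $a^{-L}$. By inclusion--exclusion and \eqref{tune}, if $c_3$ is small enough,
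$$\mathbb E\,\vol U_w\ \ge\ n_0\vol T'-O(a^{-2hM})(n_0\vol T')^2\ \ge\ c\,a^{2hM}.$$

The set $U_w$ lies in a ball of radius $O(c_2)$. So the set of $p\in\cP$ with $|p|\le c_1/2$ and $\pi(p)\in U_w$ has measure at least $c\vol U_w$. For such $p$, and for $(\mathbf c,\beta,q)\in\mathcal R$, Lemma \ref{inner} shows that
$$(\mathbf c,\beta,p,w,q)\in\cB(9-\sigma)\exp([-\eps,\eps]Z).$$

On the other hand, fix $w$ and $(\mathbf c,\beta,q)\in\mathcal R$. By Lemma \ref{outer}, the $p$ with $|p|\le c_1$ for which this point lies in $\cB(9+\sigma)$ form a set of measure
$$O(a^{-L}\vol T)=O(\sigma a^{2hM}),$$
by \eqref{volumes} and \eqref{tune}. This is negligible compared with $a^{2hM}$. Integrating over $w$ and $\mathcal R$, we see that the set in Proposition \ref{key} has volume at least $c\,\sigma^{33}a^{2hM}$. By \eqref{loss} this is at least $c\,\sigma^{34}$. \qed

\begin{proof}[Proof of Corollary \ref{rough}]
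In exponential coordinates, multiplication by $\exp(tZ)$ is translation by $tZ$. So the set in Proposition \ref{key} lies in $\partial\cB(9)+[-\eps,\eps]Z$. The latter therefore has volume at least $c\,\eps^{34/(K-1)}$ for all small $\eps$, which gives the bound on the box dimension.

If the sphere had finite $(\dim G-1)$-dimensional Hausdorff measure, then the number of its points on a line parallel to $Z$ would be an integrable function of the line, by Eilenberg's inequality. The same volume would then be $O(\eps)$, which is false for $K>35$.
\end{proof}

\section{The volume of balls}

We now prove Theorem \ref{volume}. Choose the least $K\ge5$ such that
$$\delta':=\frac{34}{K-1}<\min\Big(\delta,\frac13\Big),$$
and let $G$ be the group of Proposition \ref{key}. Its class is $r=O(\delta^{-15})$. Let $Q_1$ be its homogeneous dimension.

Let $S_1$ consist of $e$ and the exponentials of the vertices of the unit ball of the norm. These are rational points, so they generate a lattice $\Gamma_1$. The limit norm of its word metric $\rho$ is the given norm. Let $z$ generate $\Gamma_1\cap\exp(\R Z)$.

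\begin{lemma}\label{discrete}
For every $c_0>0$ there is $c>0$ such that, for all large $n$,
$$\big|S_1^n\cdot\{z^j:|j|\le c_0n^{r-1}\}\big|\ge|S_1^n|+c\,n^{Q_1-\delta'}.$$
\end{lemma}

\begin{proof}
Apply Proposition \ref{key} with $\eps=c'/n$, where $c'$ is small, and dilate by $n/9$. We get a set of volume at least $c\,n^{Q_1-\delta'}$. Each of its points $g$ satisfies $d(e,g)>n+\sigma n/9$. It can also be written $g=g'\exp(tZ)$, with $d(e,g')\le n-\sigma n/9$ and $|t|\le c'n^{r-1}$.

Write $g=\gamma g''$, with $\gamma\in\Gamma_1$ and $g''$ in a bounded fundamental domain. This gives at least $c\,n^{Q_1-\delta'}$ distinct elements $\gamma$. Since $Z$ is central, for each of them some $\gamma z^{-j}$ with $|j|\le c_0n^{r-1}$ is at bounded distance from $g'$.

By Theorem \ref{main}, $\rho-d=O(n^{2/3})$ at these points. This is $o(\sigma n)$, because $\sigma$ is of order $n^{-1/(K-1)}$. Hence $\gamma\notin S_1^n$ and $\gamma z^{-j}\in S_1^n$.
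\end{proof}

Let $\Delta_m=\Z\ltimes\Z[X]/(X^m)$, where the generator of $\Z$ acts by multiplication by $1+X$. It is a lattice in a stratified metabelian group of class $m$. For $m\ge2$ its center is generated by $z_m=X^{m-1}$. The word length of $z_m^j$ is comparable to $|j|^{1/m}$, and $\Delta_m/\langle z_m\rangle=\Delta_{m-1}$.

\begin{proof}[Proof of Theorem \ref{volume}]
Let $S_2\ni e$ be a finite symmetric generating set of $\Delta_{r-1}$. Let $\bar S$ be its image in $\Delta_{r-2}$, and let $Q_2$ be the degree of growth of $\Delta_{r-2}$. Put
$$\Gamma=(\Gamma_1\times\Delta_{r-1})/\langle(z,z_{r-1}^{-1})\rangle,$$
and let $S$ be the image of $S_1\times S_2$. The group $\Gamma$ is an extension of $\Delta_{r-2}$ by $\Gamma_1$, so it is torsion-free. It has class $r$ and derived length at most $3$.

The ball $S^n$ is the image of $S_1^n\times S_2^n$, and it projects onto $\bar S^n$. Let $\bar g\in\bar S^n$, and choose a lift $g\in S_2^n$. The fiber of $S^n$ over $\bar g$ has as many elements as
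$$S_1^n\cdot\{z^j:j\in J\},\qquad J=\{j:\ gz_{r-1}^j\in S_2^n\}.$$
The set $J$ contains $0$, and its elements are $O(n^{r-1})$. So the $z^j$ with $j\in J$ have length $O(n^{1-1/r})$ in $\Gamma_1$. By \eqref{pansu}, every fiber has between $|S_1^n|$ and $(1+o(1))|S_1^n|$ elements. Hence $|S^n|\sim|S_1^n||\bar S^n|$ and $Q=Q_1+Q_2$. Applying Corollary \ref{strat} to $\Gamma_1$ and to $\Delta_{r-2}$, we obtain
$$|S_1^n|\,|\bar S^n|=c_Sn^Q+O(n^{Q-1/3}).$$

If $\bar g\in\bar S^{\lfloor n/2\rfloor}$, we can choose $g\in S_2^{\lfloor n/2\rfloor}$. Then $J$ contains all $j$ with $|j|\le c_0n^{r-1}$, for some constant $c_0>0$. Lemma \ref{discrete} applies to each of these fibers, and gives
$$|S^n|\ \ge\ |S_1^n|\,|\bar S^n|+c\,n^{Q_1-\delta'}\,|\bar S^{\lfloor n/2\rfloor}|\ \ge\ c_Sn^Q+c'n^{Q-\delta'}-O(n^{Q-1/3}).$$
Since $\delta'<\min(\delta,\frac13)$, the theorem follows.
\end{proof}

\begin{remark}[Comparison with $d_\infty$]\label{oneoverr}
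Let $r\ge3$. Form the central product of $\Delta_r$ and $\Delta_{r-1}$ by identifying $z_r$ with $z_{r-1}$. Generate it by the two standard generators of each factor and their inverses. The graded group is the product of the Lie groups of $\Delta_r$ and $\Delta_{r-2}$, and $d_\infty$ is the sum of the metrics on the two factors.

In $\Z[X]/(X^{r-1})$ we have $n((1+X)^n-1)^{r-2}=n^{r-1}X^{r-2}$. Expand the power on the left and separate the terms by sign. This gives two positive words in the generators of $\Delta_{r-1}$, of the same length comparable to $n$, whose values differ by $z_r^{n^{r-1}}$. Both are geodesic, and their length is the limit norm of their projection.

In the graded group, the components of these two elements in the first factor are at distance at least $c\,n^{1-1/r}$ from each other. So one of the two elements satisfies $d_\infty-\rho\ge c'n^{1-1/r}$, whatever the choice of the subspaces $m_p$.
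\end{remark}

\end{document}
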